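\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{assumptions}[lemma]{Assumptions}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\RG}{R\Gamma}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dt}{\mathrm{det}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Disp}{\mathrm{Disp}}
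\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Invertible $E(n)$-local spectra up to height $p-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Biedermann identified the exotic part of the $E(n)$-local Picard group with the obstruction group $\Ext^{2p-1,2p-2}(E(n)_*,E(n)_*)$ when $p>n+1$ and $4p-3>n^2+n$. For $p\ge5$ we prove this isomorphism at all heights $n\le p-1$, and we evaluate the Ext-group. The main case is $n=p-1$, the first height at which comodules have infinite injective dimension. There the Picard group is $\ZZ\oplus\ZZ/p\oplus\ZZ/p$. The proof expresses the cohomology of the stack of one-dimensional $p$-divisible groups as the trace of a functor that contracts weights, and then uses the Cartier operator.
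\end{abstract}

\maketitle

\section{Introduction}

The Picard group of a stable homotopy category consists of the isomorphism classes of objects that are invertible under the smash product. Among all spectra only the spheres are invertible. After localization at the Johnson--Wilson spectrum $E(n)$ at a prime $p$ there can be more. Hovey and Sadofsky \cite{HS} showed that the Picard group of the $E(n)$-local category splits as
$$\Pic(E(n))\cong\ZZ\oplus\Pic^0(E(n)),$$
where the second summand consists of the local spectra $X$ with $E(n)_*X\cong E(n)_*$ as comodules. To compute it is therefore to classify the realizations of one comodule. We abbreviate $\Ext^{s,t}=\Ext^{s,t}_{E(n)_*E(n)}(E(n)_*,E(n)_*)$.

In \cite{HS} the group $\Pic^0(E(n))$ is shown to vanish for $2p-2>n^2+n$. Kamiya and Shimomura \cite{KS} related it to Adams differentials in general. From the obstruction calculus of his tower of interpolation categories, Biedermann \cite[Theorem 6.3]{Bie} obtained an isomorphism
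\begin{equation}\label{bie}
\Pic^0(E(n))\cong\Ext^{2p-1,2p-2}
\end{equation}
for $p>n+1$ and $4p-3>n^2+n$. This allows heights up to about $2\sqrt p$.

In Theorem \ref{main} we prove \eqref{bie} for all $p\ge5$ and all $n\le p-1$, and we compute the right hand side. Together with the known cases $p=2$ \cite{HS} and $p=3$ \cite{HS,GHMR} this gives
$$\Pic(E(n))\cong\begin{cases}
\ZZ,& n<p-1,\\
\ZZ\oplus\ZZ/p\oplus\ZZ/p,& n=p-1,\ p\text{ odd},\\
\ZZ\oplus\ZZ/2,& n=1,\ p=2.
\end{cases}$$
Our main concern is the second line, and the first is obtained on the way to it. To our knowledge the second line was known only for $p=3$, where it is due to Goerss, Henn, Mahowald and Rezk. We do not determine the group for $n\ge p$.

The closest recent results concern the exotic Picard group $\kappa_n$ of the $K(n)$-local category. For $n=p-1$ it contains an element of order $p$ by \cite{BGHS}, and its descent filtration is bounded in \cite{BLL}. We use the calculations of \cite{BLL} in high cohomological degrees. What has to be added is control of the groups $\Ext^{s,t}$ with $s\le n^2+n$. Culver and Zhang \cite{CZ} approached such groups through Greek letter elements, and perfectoid methods are applied to related questions in \cite{BSSW,BMR}.

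We proceed differently. In Section \ref{sec:disp} the cohomology of a vector bundle on the stack of displays is written as the trace of an endofunctor on a category of representations. This functor divides weights by $p$, and in the cases listed in Theorem \ref{acyclic} it is locally nilpotent. The idea is modelled on categorical traces of Frobenius, see \cite{Zhu}, and on the treatment of finite groups of Lie type in \cite{BNP}. In Section \ref{sec:bt} we recognize the acyclic bundles as terms of de Rham complexes. It follows in Section \ref{sec:van} that a Cartier operator is both bijective and locally nilpotent on the groups we want to kill. At height $p-1$ one term of the complex is not covered by Theorem \ref{acyclic}. We deal with it in Theorem \ref{frob}, by combining a partial hard Lefschetz theorem with the decomposition of Deligne and Illusie \cite{DI}. One internal degree then survives, and we compute it in Lemma \ref{stab}. Section \ref{sec:pic} returns to topology. The formal properties of traces are collected in Appendix \ref{app}.

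\section{The cohomology of displays}\label{sec:disp}

In Subsection \ref{ss:weights} we introduce the stack of displays and the functors whose traces compute its cohomology. In Subsection \ref{ss:acyclic} we show that some of these traces vanish.

\begin{assumptions}
Throughout, $p\ge5$ and $q=2p-2$. Unless stated otherwise, $2\le n\le p-1$ and $d=n-1$, and schemes and stacks are over $\FF_p$. For an affine group scheme $\Gamma$, let $\cC(\Gamma)$ be the derived dg category of complexes of representations with finite dimensional total cohomology.
\end{assumptions}

\subsection{The display group and its weights}\label{ss:weights}

\begin{definition}
Let $W$ be the ring scheme of Witt vectors, with Frobenius $\sigma$ and Verschiebung $V$, and put $K=\GL_n(W)$. Let $P_+$ and $P_-$ be the upper and the lower parabolic subgroup of $\GL_n$ with blocks of size $1$ and $d$. Let $K_\pm\subset K$ be their preimages. The homomorphism
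$$\Phi\colon K_+\to K_-,\qquad
\begin{pmatrix}a&b\\ Vc&a'\end{pmatrix}\mapsto\begin{pmatrix}\sigma a&p\,\sigma b\\ c&\sigma a'\end{pmatrix}$$
is faithfully flat. We call its kernel $N$. The {\bf stack of displays} $\Disp$ is the quotient of $K$ by the action $h\cdot g=hg\Phi(h)^{-1}$ of $K_+$. It classifies the displays of \cite{Zink}, not necessarily nilpotent, of rank $n$ and dimension $d$.
\end{definition}

Let $\DD$ be the standard representation of $\GL_n$ and $\dt=\Lambda^n\DD$. Let $\omega\subset\DD$ be the line preserved by $P_+$, and put $\cQ=\DD/\omega$. Representations of $K_+$ define vector bundles on $\Disp$. The matrix $g$ is an isomorphism $\Phi^*\DD\cong\DD$ of bundles. It yields $\dt^p\cong\dt$ and an exact sequence
\begin{equation}\label{conj}
0\to\cQ^{(1)}\to\DD\xrightarrow{\ \pi\ }\omega^p\to0,
\end{equation}
where $(1)$ is the Frobenius twist. The Hasse invariant $v_1$ is the section $\pi|_\omega$ of $\omega^{p-1}$. Its zero locus is $D=[Z/K_+]$, where $Z\subset K$ is the preimage of a hyperplane in $K/K_-=\mathbb P^d$.

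We embed the diagonal torus in $K$ by Teichm\"uller representatives. Its characters are written $\nu=\sum_{i=0}^d\nu_ie_i$, where $e_0$ is the weight of $\omega$. The {\bf degree} of $\nu$ is $|\nu|=\sum\nu_i$. The index $l$ always runs from $1$ to $d$. The weights of a complex are by definition those of its cohomology.

\begin{definition}
Let $\cO(1)$ be the character $e_0$ of $K_-$. For $M\in\cC(K_-)$ let $IM\in\cC(K)$ and $I_DM\in\cC(K_+)$ be the cohomology of the associated complex of sheaves on $K/K_-$ and on $Z/K_-$. There is a triangle
\begin{equation}\label{hyper}
\omega\otimes I(M(-1))\to IM\to I_DM .
\end{equation}
The functor $\Phi_*=I\circ\RG(N,-)$ is right adjoint to $\Phi^*\colon\cC(K)\to\cC(K_+)$. For a finite dimensional representation $\cV$ of $K_+$ we define endofunctors of $\cC(K)$ and $\cC(K_-)$, respectively, by
$$\Psi_\cV(M)=\Phi_*(\cV\otimes M),\qquad\Theta_\cV(M)=\RG(N,\cV\otimes I_DM).$$
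\end{definition}

The next lemma shows in particular that these functors preserve finiteness. Let $\mathfrak p$ be the Lie algebra of $P_+$. A weight $\tau$ of $\Lambda^*\mathfrak p^*$ satisfies
\begin{equation}\label{tau}
|\tau|=0,\qquad -d\le\tau_0\le0,\qquad\tau_l\ge1-d .
\end{equation}

\begin{lemma}\label{weights}
\begin{enumerate}
\item For $M\in\cC(K_+)$ the complex $\RG(N,M)$ lies in $\cC(K_-)$. Its weights have the form
\begin{equation}\label{xi}
\xi=\eta+\sum_{l\in S}(e_l-e_0),\qquad S\subset\{1,\dots,d\},
\end{equation}
where $p\eta=\nu+\tau$ for weights $\nu$ of $M$ and $\tau$ of $\Lambda^*\mathfrak p^*$. It vanishes if $M$ is a representation of $P_+$ with $H^*(\mathfrak p,M)=0$.
\item Let $M\in\cC(K_-)$, and write its weights in the form \eqref{xi}. For each weight $\mu$ of $IM$ there is one of them such that $|\mu|=|\eta|$ and, for all $i$,
$$\min_j\eta_j\le\mu_i\le\max(\eta_0-\#S,\eta_1,\dots,\eta_d).$$
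\end{enumerate}
\end{lemma}

\begin{proof}
(i) The kernel $W[\sigma]$ is the divided power hull of the origin in $\GG_a$ \cite[Lemma 3.2.6]{Dri}. So if $G$ is $\GL_n$, $P_+$ or a vector group, then $G(W)[\sigma]$ is the divided power hull of the unit in $G$. Its divided power de Rham complex is an injective resolution of the trivial representation. Therefore
\begin{equation}\label{lie}
H^*(G(W)[\sigma],M)\cong H^*(\mathrm{Lie}\,G,M).
\end{equation}
The group $N$ is given by $c=0$, $\sigma a=1$, $\sigma a'=1$ and $\sigma^2b=0$. It is thus an extension of $W[\sigma]^d$, with coordinate $\sigma b$, by $P_+(W)[\sigma]$. The dual Lie algebra of this vector group has the weights $p(e_l-e_0)$. Now apply the Hochschild--Serre spectral sequence, and note that $\Phi$ is the $p$-th power map on the torus.

(ii) We may assume that $M$ is simple, so that it is a representation of $P_-$. Then $IM$ is also its derived induction from the lower Borel subgroup of $\GL_n$, over which $M$ is filtered by characters $\xi$. Let $\mu$ be the highest weight of a composition factor of the cohomology of the line bundle $\xi$ on the flag variety. The strong linkage principle \cite[II.6.13]{Jan} implies that $(\mu_i-i)_i$ is dominated by the decreasing rearrangement of $(\xi_i-i)_i$. Hence $\mu_0\le\max_i(\xi_i-i)$ and $\mu_d\ge\min_i(\xi_i-i)+d$. Insert \eqref{xi}.
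\end{proof}

\begin{lemma}\label{traceformula}
There are equivalences
$$\RG(\Disp,\cV)\simeq\Tr(\cC(K),\Psi_\cV),\qquad\RG(D,\cV)\simeq\Tr(\cC(K_-),\Theta_\cV).$$
\end{lemma}

\begin{proof}
Let $K_+\times K_-$ act on $Z$ by left and right translation. Then $\mathcal B=\RG(N,\cV\otimes\cO(Z))$ is a complex of representations of $K_-\times K_-$. The cohomology of its restriction to the diagonal is $\RG(K_+,\cV\otimes\cO(Z))=\RG(D,\cV)$, and the functor with kernel $\mathcal B$ is $\Theta_\cV$. So Lemma \ref{traces}(iii) gives the second formula. For the first, replace $Z$ by $K$ and use Lemma \ref{traces}(i) as well.
\end{proof}

\subsection{Acyclic representations}\label{ss:acyclic}

Let $\cC_m\subset\cC(K)$ consist of the complexes whose weights have degree $m$ and nonnegative coordinates. As thick subcategories, $\cC_0$ is generated by $\FF_p$ and $\cC_1$ by $\DD$.

\begin{lemma}\label{attract}
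Suppose that all weights $\lambda$ of $\cV$ satisfy $|\lambda|=m(p-1)$, $\lambda_0\ge0$ and $\lambda_l\ge-1$. Then $\Psi_\cV$ preserves $\cC_m$, and each object is carried into $\cC_m$ by a power of $\Psi_\cV$. Hence $\RG(\Disp,\cV)\simeq\Tr(\cC_m,\Psi_\cV)$.
\end{lemma}

\begin{proof}
Let the weights of $M$ have coordinates $\ge-c$, where $c\ge0$. By \eqref{tau}, the $\eta$ that occur for $\cV\otimes M$ satisfy $p\eta_i\ge-c-d\ge-c-(p-2)$. Thus $\eta_i\ge-\max(c-1,0)$, and by Lemma \ref{weights}(ii) the same bound holds for $\Psi_\cV M$. Degree $m+e$ is sent to degree $m+e/p$, so the parts with $e\ne0$ are eventually annihilated. The last claim follows from Lemma \ref{traces}(ii).
\end{proof}

\begin{lemma}\label{link}
Let $1\le m<p$.
\begin{enumerate}
\item Let the weights of $M\in\cC(K_+)$ be nonnegative of degree $m$. When Lemma \ref{weights}{\rm(i)} is applied to $\omega^{-m}\otimes M$, only $\eta=0$ and $\eta=e_l-e_0$ occur. The first requires that $me_0$ is a weight of $M$, and the second requires $m+d\ge p$.
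\item If $M\in\cC_m$ does not have the weight $me_0$, then $\RG(N,\omega^{-m}\otimes M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|\eta|=0$ and $\eta_l\ge0$. The number $p\eta_0=\nu_0-m+\tau_0$ lies between $-m-d>-2p$ and $0$.

(ii) We may assume that $M$ is simple, with highest weight a partition $\lambda\ne(m)$ of $m$. Then
$$H^*(\mathfrak p,\omega^{-m}\otimes M)=\Ext^*_{U\mathfrak{gl}_n}(U\mathfrak{gl}_n\otimes_{U\mathfrak p}\omega^m,M).$$
The central Capelli elements act on a module of highest weight $\lambda$ through the elementary symmetric functions of the numbers $\lambda_i+d-i$. So the Ext-group vanishes unless $\lambda$ and $(m)$ give the same multiset of residues modulo $p$. A partition of $m<p$ has no hook of length $p$. Hence, if one of its numbers $\lambda_i+d-i$ is at least $p$, subtracting $p$ from it gives another one. Such a set of numbers is determined by its residues.
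\end{proof}

\begin{theorem}\label{acyclic}
The following sheaves on $\Disp$ have no cohomology.
\begin{enumerate}
\item $\cV_{j,k}=\Lambda^j\cQ^{(1)}\otimes\omega^{k(p-1)-j}$, if $j,k\ge1$, $j+k<p$ and $(j,k,n)\ne(1,1,p-1)$.
\item $\Lambda^i\DD^*\otimes\omega^i$, if $1\le i\le d$.
\item $\omega^{k(p-1)}|_D$, if $2\le k\le p-1$ and $(k,n)\ne(2,p-1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{traces}(ii) it suffices to show that the functor in question is locally nilpotent.

(i) Lemma \ref{attract} applies with $m=j+k$. We have $\cV_{j,k}=\omega^{-m}\otimes\Phi^*R$, where each weight of $R$ is $ke_0$ plus a sum of $j$ distinct $e_l$. Let $M\in\cC_m$. By Lemmas \ref{link}(i) and \ref{weights}(ii), the weights of $\Psi M$ have coordinates at most $\max(k,2)$, and at most $k$ if $m+d<p$. Under our hypotheses they are less than $m$. So $\Psi^2M=0$ by Lemma \ref{link}(ii).

(ii) Lemma \ref{attract} applies with $m=0$. On the projective space $K/K_+$ the bundle $\omega^i$ has degree $-i$ and no cohomology. Therefore $\RG(K,\Psi\FF_p)=\RG(K_+,\Lambda^i\DD^*\otimes\omega^i)=0$. The lowest cohomology of a nonzero object of $\cC_0$ has invariants, so $\Psi\FF_p=0$.

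(iii) Say that $M\in\cC(K_-)$ has type $c\ge0$ if the weights of $M(-1)$ have the form \eqref{xi} with all $\eta_i\ge-c$. By \eqref{hyper} the weights of $I_DM$ then have coordinates $\ge-c$. We have $\omega^{k(p-1)}=\Phi^*\cO(1)\otimes\omega^{k(p-1)-p}$, and the last exponent is nonnegative. The estimate in the proof of Lemma \ref{attract} shows that $\Theta M$ has type $\max(c-1,0)$, and degrees behave as they do there. After finitely many steps the weights of $I_DM$ are thus nonnegative of degree $k$. By Lemma \ref{link}(i), one more step leads to an object all of whose weights have the form
\begin{equation}\label{special}
ke_0+\eta+\sum_{l\in S}(e_l-e_0),\qquad\eta\in\{0,e_1-e_0,\dots,e_d-e_0\}.
\end{equation}
Here $\eta\ne0$ is possible only if $k+d\ge p$, and then $k\ge3$ by hypothesis.

Let $M$ be a composition factor of this object. Suppose that $ke_0$ is not a weight of $M$. By Lemma \ref{weights}(ii), $IM\in\cC_k$ has coordinates less than $k$, and $I(M(-1))\in\cC_{k-1}$ has coordinates less than $k-1$. Since $\omega^{k(p-1)}=\omega^{-k}\otimes\Phi^*\cO(k)$, Lemma \ref{link}(ii) and \eqref{hyper} give $\Theta M=0$. Otherwise $M=\cO(k)$ and $I_DM=\Sym^k\cQ$. Then $\Theta M$ has only weights \eqref{special} with $\eta\ne0$, and $\Theta^2M=0$ by the first case.
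\end{proof}

\begin{lemma}\label{glr}
Let $\cV$ be a finite dimensional representation of $\GL_r$ of nonzero degree whose weights $\lambda$ satisfy $|\lambda_i|\le p-1-r$ for all $i$. Then $H^*(\GL_r(\ZZ_p),\cV)=0$.
\end{lemma}

\begin{proof}
By Lang's theorem, $B\GL_r(\ZZ_p)$ is the quotient of $\GL_r(W)$ by $\sigma$-conjugation. As in Lemma \ref{traceformula}, the cohomology is the trace of $M\mapsto\RG(\GL_r(W)[\sigma],\cV\otimes M)$. By \eqref{lie} this functor sends a weight $\nu$ to weights $(\nu+\lambda+\tau)/p$ with $|\tau|=0$ and $|\lambda_i+\tau_i|\le p-2$. From some iterate on, only the weight zero occurs. The next iterate has nonzero degree as well, so it vanishes.
\end{proof}

\section{The stack of $p$-divisible groups}\label{sec:bt}

Let $\cX$ be the stack of $p$-divisible groups $G$ of height $n$ and dimension one. We compare it with displays and with formal groups in Subsection \ref{ss:comp}. Its de Rham complexes are described in Subsection \ref{ss:dr}.

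\begin{remark}\label{cover}
We can treat $\cX$ as a smooth variety of dimension $d$ that lifts modulo $p^2$. Choose a smooth affine $\ZZ/p^2$-scheme $\tilde X$ with a $p$-divisible group that is a universal deformation at each closed point, and whose formal part takes all heights $1,\dots,n$. An affine cover of one of the Shimura varieties in \cite[III.4]{HT} will do. By \cite[4.4, 4.8]{Ill} the maps from $\tilde X$ to the stacks of truncated groups are smooth and surjective. Passing to the limit, we see that $\tilde X$ is an affine, faithfully flat and formally \'etale cover of the stack of $p$-divisible groups over $\ZZ/p^2$. Each term $\tilde X_s$ of its \v Cech nerve is formally \'etale over $\tilde X$, and is a filtered limit of smooth affine $\tilde X$-schemes.

We compute all cohomology on the reduction $X_\bullet$ of this nerve. There $\Omega^1$ is a vector bundle of rank $d$, and the Cartier isomorphism holds. The closed substacks $\cX_t$, defined by $v_1=\dots=v_{t-1}=0$, are smooth of codimension $t-1$ in the same sense. The last one is $\cX_n=[\mathrm{Spec}\,\FF_{p^n}/\GG]$, where $\GG$ is the extended Morava stabilizer group.
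\end{remark}

\subsection{Displays and formal groups}\label{ss:comp}

Lau's display functor \cite[Proposition 2.1]{Lau}, applied to the dual of $G$, is a map $\cX\to\Disp$. It pulls $\omega\subset\DD$ back to the Hodge filtration of the contravariant Dieudonn\'e crystal of $G$, and $v_1$ to the usual Hasse invariant. We also write $D$ for $\cX_2$.

\begin{lemma}\label{compare}
For a finite dimensional representation $\cV$ of $P_+$, this map induces isomorphisms on the cohomology of $\cV$ and of $\cV|_D$. On $\cX\setminus D$ the bundles $\cV_{j,k}$ with $1\le j\le d$ have no cohomology, for any $k$.
\end{lemma}

\begin{proof}
The dual of $G$ is infinitesimal, and its display is nilpotent, exactly when $v_1$ is nilpotent. Infinitesimal $p$-divisible groups are equivalent to nilpotent displays \cite[Theorem C]{Lau}. So the map is an isomorphism over every infinitesimal neighbourhood of $D$, and hence on cohomology with supports in $D$.

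If $v_1$ is invertible, then $g=u_+g_0u_-$ with $g_0$ block diagonal and $u_\pm$ block unipotent. Put $h=u'u_+^{-1}$, where $u'$ arises from $u_-$ by applying $V$ to the lower left block. If $u_\pm\equiv1$ modulo $V^m$, then $h\equiv1$ modulo $V^m$, and $h\cdot g\equiv g_0$ modulo $V^{m+1}$. By iteration $g$ is equivalent to a block diagonal matrix, and by Lang's theorem it is locally equivalent to $1$. Thus $\Disp\setminus D$ is the classifying stack of $\ZZ_p^\times\times\GL_d(\ZZ_p)$. On the other hand $\cX\setminus D$ is the classifying stack of an extension of this group by $(T_p\mu_{p^\infty})^d$, which is linearly reductive. This proves the first claim.

The central subgroup $\mu_{p-1}\subset\GL_d(\ZZ_p)$ acts on $\cV_{j,k}$ by the $j$-th power. Since $d<p-1$, the second claim follows.
\end{proof}

We use the chromatic comodules
$$M^t=v_t^{-1}BP_*/(p^\infty,v_1^\infty,\dots,v_{t-1}^\infty),\qquad M_1^{t-1}=v_t^{-1}BP_*/(p,v_1^\infty,\dots,v_{t-1}^\infty),$$
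and write $H^{s,u}(M)=\Ext^{s,u}_{BP_*BP}(BP_*,M)$. Thus $H^{*,2w}(M)$ is the cohomology of $M\otimes\omega^w$ on the stack of formal groups.

\begin{lemma}\label{strata}
Filter $\RG_D(\cX,\omega^w)$ by the supports $\cX_t$, for $2\le t\le n$. The cohomology of the $t$-th layer is
$$H^{*-t+1,2w}(M_1^{t-1})\otimes H^*(\GL_{n-t}(\ZZ_p),\FF_p).$$
\end{lemma}

\begin{proof}
Up to the shift, the layer is the cohomology of the pullback of $M_1^{t-1}\otimes\omega^w$ to $\cX$. This sheaf is a union of sheaves on infinitesimal neighbourhoods of $\cX_t\setminus\cX_{t+1}$. There $G$ is an extension of an \'etale group $G^{\mathrm{et}}$ of height $r=n-t$ by a formal group $G^\circ$ of height $t$ \cite[II.4.9]{Mes}. The map $G\mapsto(G^\circ,G^{\mathrm{et}})$ exhibits such a neighbourhood as a gerbe over the product of $B\GL_r(\ZZ_p)$ with the corresponding neighbourhood in the stack of formal groups.

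The band $\Hom(G^{\mathrm{et}},G^\circ)$ is locally $(T_pG^\circ)^r$. Since $t\ge2$, its Cartier dual is a formal Lie group of dimension $r(t-1)$. The cohomology of the band is therefore the exterior algebra on the Lie algebra of this formal group. Locally, and as a representation of $\GL_r(\ZZ_p)$, this is the exterior algebra on $t-1$ copies of the dual standard representation. Its weights have coordinates of absolute value at most $t-1\le p-1-r$. By Lemma \ref{glr} only exterior degree zero contributes.
\end{proof}

\subsection{De Rham complexes}\label{ss:dr}

Let $L$ be the cup product with the first Chern class of $\omega$. It acts on Hodge cohomology. It also acts on de Rham cohomology, where it raises the Hodge filtration by one.

\begin{lemma}\label{forms}
\begin{enumerate}
\item $\Omega^d\cong\omega^n\otimes\dt^{-1}$.
\item If $\cL$ is the line bundle with $\Omega^d(\log D)\otimes\cL=\omega^{k(p-1)}$, then $\Omega^{d-j}(\log D)\otimes\cL\cong\cV_{j,k}$.
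\item There are exact sequences $0\to\Omega^{i+1}\to\Lambda^{i+1}\DD^*\otimes\omega^{i+1}\to\Omega^i\to0$ with connecting map $\pm L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Kodaira--Spencer map identifies the tangent bundle $\mathcal T$ with $\cQ\otimes\omega^{-1}$, which gives (i). The map $\pi$ in \eqref{conj} is horizontal. Hence the derivative $\mathcal T\to\omega^{p-1}|_D$ of $v_1$ is induced by $\pi$, and its kernel $\mathcal T(-\log D)$ is $\cQ^{(1)}\otimes\omega^{-1}$. This gives (ii).

A local generator $e$ of $\omega$ splits $0\to\cO\to\DD\otimes\omega^{-1}\to\mathcal T\to0$ by $e^{-1}\nabla e$. Replacing $e$ by $ue$ changes the splitting by $\dd\log u$. Dualize and take exterior powers to obtain (iii).
\end{proof}

Let $\Fr$ be the absolute Frobenius. The isomorphism $\dt\cong\Fr^*\dt$ gives $\dt$ a connection, and we denote the resulting de Rham cohomology by $H^*_{\mathrm{dR}}$. Frobenius defines a map $\varphi_0\colon H^*(\cX,\dt)\to H^*_{\mathrm{dR}}$. The next lemma is the theorem of Deligne and Illusie \cite{DI}. We recall the construction, in the form used in \cite{AS}, because we need its compatibility with $L$.

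\begin{lemma}\label{di}
There are maps $\varphi_i\colon H^{*-i}(\cX,\Omega^i\otimes\dt)\to H^*_{\mathrm{dR}}$ for $1\le i\le d$ such that $\sum_{i=0}^d\varphi_i$ is an isomorphism and $L\varphi_i=\varphi_{i+1}L$ for $0\le i<d$.
\end{lemma}

\begin{proof}
Two local lifts $\phi,\phi'$ of Frobenius to $\tilde X_s$ differ by $p\,h\circ\dd$ for a linear map $h\colon\Omega^1\to\Fr_*\cO$. Let $\mathcal N$ be the sheaf of triples $(\phi,f,\alpha)$, with $f\in\Fr_*\cO$ and $\alpha\in\Omega^1$, modulo the relation $(\phi',f,\alpha)\sim(\phi,f+h\alpha,\alpha)$. Lifts of Frobenius pull back along formally \'etale maps. So $\mathcal N$ is an extension of $\Omega^1$ by $\Fr_*\cO$ on $X_\bullet$.

Let $\mathcal K$ be the complex $\Fr_*\cO\to\mathcal N$ in degrees $0$ and $1$. The formula $(\phi,f,\alpha)\mapsto\dd f+\phi^*\alpha/p$ defines a map $\mathcal K\to\Fr_*\Omega^\bullet$. We obtain maps of dg algebras
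$$\textstyle\bigoplus_i\Omega^i[-i]\longleftarrow\Sym\mathcal K\longrightarrow\Fr_*\Omega^\bullet .$$
On $\Sym^i\mathcal K$ with $i<p$ the left one is a quasi-isomorphism onto $\Omega^i[-i]$, and the right one induces the inverse Cartier isomorphism. Tensoring with $\dt$ defines $\varphi_i$.

For a unit $u$ on $\tilde X_s$ write $\phi(u)=u^p(1+p\,\delta u)$. The homomorphism $u\mapsto(\phi,-\delta u,\dd\log u)$ does not depend on $\phi$, and both maps above send its value to $\dd\log u$. Since $\omega$ lifts to $\tilde X_\bullet$, its two Chern classes come from one class in $H^2(\mathcal K)$. This proves the last claim.
\end{proof}

\section{The chromatic layers in small degrees}\label{sec:van}

Subsection \ref{ss:frob} contains the additional argument that is needed at height $p-1$. The vanishing theorem is proved in Subsection \ref{ss:cartier}. In Subsection \ref{ss:stab} we compute the groups that do not vanish.

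\subsection{Frobenius at height $p-1$}\label{ss:frob}

In this subsection $n=p-1$.

\begin{lemma}\label{finite}
The groups $H^s(\cX,\cO)$ and $H^s(\cX,\dt)$ are finite.
\end{lemma}

\begin{proof}
By Theorem \ref{acyclic}(ii) and Lemma \ref{forms}(iii), $L^d$ is injective on $H^*(\cX,\cO)$. The cup product with the class of a smooth divisor factors through restriction to the divisor. The divisor $\cX_{t+1}\subset\cX_t$ has the line bundle $\omega^{p^t-1}$, so its class is $-L$. By descending induction on $t$, a class that vanishes on $\cX_n$ is killed by $L^{n-t}$ on $\cX_t$. Hence $H^s(\cX,\cO)$ injects into the finite group $H^s(\GG,\FF_{p^n})$.

We reduce the second claim to the first. Let $J=1+VW$, embedded in $K$ as scalars. As $p\nmid n$, we have $K=\bar K\times J$, where $\bar K$ consists of the matrices with Teichm\"uller determinant. The groups $K_\pm$ and $N$ and the map $\Phi$ split accordingly, and $\Disp=[\bar K/\bar K_+]\times B(1+p\ZZ_p)$. By the K\"unneth formula it suffices to treat $[\bar K/\bar K_+]$, and Lemmas \ref{weights}, \ref{traceformula} and \ref{attract} hold for the barred groups. For the rest of this proof $\cC_m$, $\Phi_*$ and $\Psi$ refer to those groups.

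Put $A=\RG(\bar K,\FF_p)$. For $\cW\in\cC(\bar K_+)$ the complex $\RG(\bar K_+,\cW)$ is an $A$-bimodule, through $\Phi$ and through the inclusion. Let $T(\cW)$ be its Hochschild homology. By Lemma \ref{attract}, $T(\FF_p)$ is the cohomology of $\cO$ on $[\bar K/\bar K_+]$, which is finite in each degree.

The Casimir element acts on $\mathfrak{sl}_n$ by $2n\ne0$, so \eqref{lie} gives $H^*(\bar K,\mathfrak{sl}_n)=0$. Since $\DD^*\otimes\DD=\FF_p\oplus\mathfrak{sl}_n$, the functor $\DD\otimes-\colon\cC_0\to\cC_1$ is an equivalence. The character $\dt$ has degree $p-1$. Lemma \ref{attract} therefore identifies its cohomology with
$$\Tr(\cC_1,\Psi_{\dt})=T(\cW_0),\qquad\cW_0=\Phi^*\DD^*\otimes\DD\otimes\dt .$$

Call $\cW$ admissible if $\Phi_*\cW$ is the sum of an object $u(\cW)\in\cC_0$ and an object of the thick subcategory generated by $\mathfrak{sl}_n$. These two subcategories are orthogonal to each other. So the admissible objects form a triangulated subcategory, $u$ is exact, and $\RG(\bar K_+,\cW)=\RG(\bar K,u(\cW))$. The object $\FF_p$ is admissible. So is $\cW_0$, because $\Phi_*\cW_0=\DD^*\otimes\Psi_{\dt}\DD$. If $u(\cW)$ lies in degrees $\ge e$, then so does $T(\cW)$. Indeed, the normalized Hochschild complex has an exhaustive filtration with layers $\RG(\bar K_+,\cW)\otimes(A/\FF_p)^{\otimes s}[s]$, and $A/\FF_p$ lies in positive degrees.

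Clearly $H^0u(\FF_p)=\FF_p$. We claim that $H^1u(\FF_p)=0$. This representation is induced from $H^1(\bar N,\FF_p)$ and has trivial composition factors. So we must show that there is no nonzero $\bar K_+$-invariant homomorphism $\bar N\to\GG_a$. Let $\chi\colon W^\times\to\GG_a$ be given by $\chi(x)=x_1/x_0^p$. By the proof of Lemma \ref{weights}, the homomorphisms $N\to\GG_a$ of weight zero form a space of dimension at most $\dim H^1(\mathfrak p)=2$. It is spanned by $\chi(a)$ and $\chi\circ\det$. The first is not invariant: conjugating $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ by $\left(\begin{smallmatrix}1&0\\Vc&1\end{smallmatrix}\right)$ changes its value by $-\sum_lb_{l,0}^pc_{l,0}$. The second is invariant, but it is nonzero on $J\cap N$. This proves the claim.

Now let $\cW$ be admissible, and let $e$ be the lowest degree of $u(\cW)$. A nonzero invariant vector in $H^eu(\cW)$ defines a map $\FF_p[-e]\to\cW$. Let $\cW'$ be its cone. By the claim, $u(\cW')$ lies in degrees $\ge e$ and $\dim H^eu(\cW')=\dim H^eu(\cW)-1$. Finitely many such steps move $u(\cW)$ above any given degree. In any given degree, $T(\cW)$ thus agrees with a finite extension of shifts of $T(\FF_p)$, and so it is finite there.
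\end{proof}

\begin{lemma}\label{lef}
The map $L\colon H^*(\cX,\Omega^i\otimes\dt)\to H^{*+1}(\cX,\Omega^{i+1}\otimes\dt)$ is bijective for $0\le i\le d-2$.
\end{lemma}

\begin{proof}
Put $j=d-i$, so that $2\le j\le p-2$. The middle term in Lemma \ref{forms}(iii), tensored with $\dt$, is $\Lambda^j\DD\otimes\omega^{p-1-j}$. By \eqref{conj} it is an extension of $\cV_{j-1,2}$ by $\cV_{j,1}$. Both are acyclic by Theorem \ref{acyclic}(i).
\end{proof}

\begin{theorem}\label{frob}
Frobenius acts bijectively on $H^*(\cX,\dt)$.
\end{theorem}

\begin{proof}
Suppose that this holds in degrees less than $e$. By Lemma \ref{finite} it is enough to prove injectivity in degree $e$. Let $x\in H^e(\cX,\dt)$ with $\Fr^*x=0$. Then $\varphi_0x$ has Hodge filtration at least $1$.

For $1\le i<d$, Lemma \ref{lef} and the induction hypothesis show that every element of $H^{e-i}(\cX,\Omega^i\otimes\dt)$ is $L^i\Fr^*x_i$ for some $x_i$ of degree $e-2i$. This element is the leading Hodge term of $L^i\varphi_0x_i$. We can therefore choose $x_1,\dots,x_{d-1}$ successively such that
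$$z=\varphi_0x-\sum_{i=1}^{d-1}L^i\varphi_0x_i$$
has Hodge filtration $d$. Then $Lz=0$, which by Lemma \ref{di} reads
$$\varphi_1(Lx)=\sum_{i=1}^{d-1}\varphi_{i+1}(L^{i+1}x_i).$$
Since $\sum\varphi_i$ is injective, $Lx=0$. As $d\ge2$, Lemma \ref{lef} gives $x=0$.
\end{proof}

\subsection{The Cartier operator}\label{ss:cartier}

The fiber of $\dt$ at the Honda formal group is a line over $\FF_{p^n}$ with a semilinear action of $\GG$. We denote it by $\dt$ as well.

\begin{theorem}\label{vanish}
Let $2\le n\le p-1$ and $1\le k\le p-1$. Then
$$H^{s,kq}(M_1^{n-1})\cong\begin{cases}H^s(\GG,\dt),&(n,k)=(p-1,1),\\0,&\text{else.}\end{cases}$$
\end{theorem}

\begin{proof}
Put $(k_0,a)=(1,n)$ if $n<p-1$, and $(k_0,a)=(2,0)$ if $n=p-1$. The bundle $\cL=\dt\otimes\omega^{-a}$ satisfies
$$\Omega^d(\log D)\otimes\cL\cong\omega^{k_0(p-1)},\qquad\cL\cong(\Fr^*\cL)(aD).$$
The second isomorphism gives $\cL$ a logarithmic connection. Since $0\le a<p$, the $i$-th cohomology sheaf of $\Fr_*(\Omega^\bullet(\log D)\otimes\cL)$ is $\Omega^i(\log D)\otimes\cL$. This is the logarithmic Cartier isomorphism: allowing a pole of order $j=1,\dots,a$ does not change the cohomology sheaves, because the residue $-j$ is invertible. Compare \cite{Hara}. Let $B^i$ be the sheaf of boundaries in degree $i$. In top degree we obtain a surjection
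$$U\colon\Fr_*\omega^{k_0(p-1)}\to\omega^{k_0(p-1)}$$
with kernel $B^d$.

By Lemma \ref{forms}(ii), the $i$-th term and the $i$-th cohomology sheaf of the complex both have the cohomology of $\cV_{d-i,k_0}$. If this bundle and $B^i$ are acyclic, then so are the cycles in degree $i$, and so is $B^{i+1}$. For $n<p-1$ we start from $B^0=0$. For $n=p-1$ we start from $B^1=(\Fr_*\cO/\cO)\otimes\dt$, which is acyclic by Theorem \ref{frob}. In both cases Theorem \ref{acyclic}(i) shows that $B^d$ is acyclic on $\cX$. It is also acyclic on $\cX\setminus D$, by Lemma \ref{compare} and the same induction starting from $B^0$. Hence $U$ is bijective on $H^*_D(\cX,\omega^{k_0(p-1)})$.

On the other hand, $U$ sends a section with a pole of order $j\ge1$ along $D$ to one with a pole of order at most $(j+a)/p$. This is less than $j$, since $a\le p-2$. So $U$ is locally nilpotent on cohomology with supports in $D$, and we conclude that $\RG_D(\cX,\omega^{k_0(p-1)})=0$. Multiplication by $v_1$ and Theorem \ref{acyclic}(iii) extend this to all $k$ with $k_0\le k\le p-1$. The second case of the theorem now follows from Lemma \ref{strata} by induction on $n$.

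It remains to treat $(n,k)=(p-1,1)$. Here $\omega^{p-1}=\Omega^d\otimes\dt$, and we let $U$ be the Cartier operator of the complex $\Omega^\bullet\otimes\dt$ without poles. Consider the maps
$$\bigoplus_{i<d}\RG(\cX,\dt)[-2i]\xrightarrow{\ \sum L^i\varphi_0\ }\RG(\cX,\tau_{<d}(\Omega^\bullet\otimes\dt))\longrightarrow\RG(\cX,\Omega^{<d}\otimes\dt).$$
The first is an equivalence by Lemmas \ref{di} and \ref{lef}. The composite induces $L^i\Fr^*$ on the $i$-th layer of the Hodge filtration, so it is an equivalence by Lemma \ref{lef} and Theorem \ref{frob}. The cone of the second map is a shift of $\RG(\cX,\ker U)$. Thus $U$ is bijective on $H^*(\cX,\omega^{p-1})$. Away from $D$ the complex is the one considered before, so $U$ is bijective on $H^*_D(\cX,\omega^{p-1})$. By Lemma \ref{strata} and the cases already proved, this is the cohomology with supports in $\cX_n$, namely $H^{*-d,q}(M_1^{n-1})$.

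The local cohomology sheaf $\mathcal H^d_{\cX_n}(\Omega^d\otimes\dt)$ contains $\dt|_{\cX_n}$ as the multiples of $\dd\log v_1\wedge\dots\wedge\dd\log v_d$. On this subsheaf $U$ is the inverse of Frobenius, and so it is bijective. On the quotient it is locally nilpotent, again because it divides pole orders by $p$. On the cohomology of the quotient, $U$ is thus both bijective and locally nilpotent. Hence the quotient is acyclic.
\end{proof}

\subsection{The determinant part of the stabilizer cohomology}\label{ss:stab}

\begin{lemma}\label{stab}
Let $n=p-1$. The dimension of $H^s(\GG,\dt)$ over $\FF_p$ is $0$ for $s<n$, is $1$ for $s=n$, and is $3$ for $s=n+1$.
\end{lemma}

\begin{proof}
Put $\FF=\FF_{p^n}$. Let $\mathbb S$ be the automorphism group of the Honda formal group over $\FF$, and let $S_1\supset S_2\supset\cdots$ be its congruence subgroups. We call $H^*(\mathbb S,\omega^w)\subset H^*(S_1,\FF)$ the part of weight $w\in\ZZ/(p^n-1)$. The fiber of $\DD$ is filtered by the lines $\omega^{p^i}$ with $0\le i<n$. By Galois descent we must find the dimension over $\FF$ of the part of weight $w_0=1+p+\dots+p^{n-1}$.

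\emph{A small complex.} Following Ravenel \cite[6.3.1--6.3.3]{Rav}, we place $S_i$ in filtration $f_i$, where $f_i=i$ for $i\le p$ and $f_{i+n}=pf_i$. The associated graded ring of $\FF[[S_1]]$ is the restricted enveloping algebra of $\mathrm{gr}\,S_1\otimes\FF$. Let $\mathfrak l$ be the Lie algebra of periodic matrix units $x_{i,j}=x_{i+n,j+n}$ with $1\le j-i\le p$, truncated above $j-i=p$. Put $x_i=x_{i,i+1}$ and $y_i=x_{i,i+p}$ for $i\in\ZZ/n$.

Since $f_{i+j}>f_i+f_j$ for $i+j>p$, the Lie algebra $\mathrm{gr}\,S_1\otimes\FF$ is the sum of $\mathfrak l$ and a central ideal. For $i\ge2$ the $p$-th power maps the $i$-th layer bijectively to the $(i+n)$-th. On the first layer, the formula $(1+x)^p\equiv1+px+x^p$ gives $x_i^{[p]}=\pm y_{i+1}$. Here and below, signs do not depend on the index. The graded ring is therefore the quotient of $U\mathfrak l$ by the central regular sequence $z_i=x_i^p\mp y_{i+1}$.

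On the Chevalley--Eilenberg resolution of $\FF$, let $\epsilon(x)$ be exterior multiplication, and let $\vartheta(x)$ be its graded commutator with the differential. Then $\vartheta(x_i)^p$ is multiplication by $\pm x_i^p$. So $\pm\epsilon(x_i)\vartheta(x_i)^{p-1}\pm\epsilon(y_{i+1})$ is a null homotopy of $z_i$, and its square is zero. We apply the construction of Shamash and Eisenbud \cite[Theorems 7.1, 7.2]{Eis}, whose proofs only use that the sequence is central and regular. It shows that the cohomology of the graded ring is computed by $\Lambda(h_{i,j})\otimes\FF[b_i:i\in\ZZ/n]$ with the differential
$$\partial=\partial_{\mathrm{CE}}+\sum_i\bigl(\pm b_i\,\iota(y_i)\pm b_{i+1}\,\iota(x_i)\,\delta_i^{\,n}\bigr)+\cdots .$$
Here $h_{i,j}$ is the dual basis, $\iota$ is contraction, and $\delta_i$ is the derivation $h\mapsto h\circ\mathrm{ad}\,x_i$. The omitted terms have degree at least two in the $b_i$. We can take the coefficient of each $b_i^2$ to be zero, because the homotopies have square zero.

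The element $h_{i,j}$ has degree $1$, filtration $j-i$ and weight $p^j-p^i$. The element $b_i$ has degree $2$, filtration $p$ and weight $p^{i+1}-p^i$. The differential $\partial$ preserves filtration and weight. The cohomology of the complex begins a spectral sequence converging to $H^*(S_1,\FF)$, whose differentials lower the filtration.

\emph{The monomials of weight $w_0$.} Give $h_{i,j}$ the content $e_j-e_i\in\ZZ^{\ZZ/n}$, give $b_i$ the content $e_{i+1}-e_i$, and add contents in a product. The content of a monomial of weight $w_0$ is
$$c=\sum_ie_i+\sum_i\eta_i(e_{i+1}-pe_i)$$
for integers $\eta_i$. Since $\sum c_i=0$, we have $\sum\eta_i=1$. Let $Y$ be the set of $i$ with $\eta_i>0$, and let $m=\sum_{i\in Y}\eta_i$. As $Y\ne\ZZ/n$, the number of factors is at least
$$-\sum_{i\in Y}c_i=pm-\#Y-\sum_{i\in Y}\eta_{i-1}>(p-2)m .$$
For $m\ge2$ this exceeds $2n-2\ge n+2$. In degrees $\le n+2$ the content is thus $c^{(a)}=\sum_ie_i+e_{a+1}-pe_a$ for some $a$. Its $a$-th coordinate is $-n$. So at least $n$ of the factors are among $b_a$, $g_a=h_{a,a+p}$, and the $h_{a,a+l}$ with $1\le l<n$. Put
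$$\theta'_a=h_{a,a+2}\cdots h_{a,a+n-1},\quad\theta_a=h_{a,a+1}\theta'_a,\quad\ell_i=h_{i,i+n},\quad f=p+\tbinom n2 .$$
There are no monomials in degrees below $n$, and those in degrees $n$ and $n+1$ are:
$$\begin{array}{c|c|c}
&\text{filtration }f&\text{filtration }f+n\\\hline
\text{degree }n&g_a\theta_a&\\
\text{degree }n+1&b_a\theta_a&g_a\theta_a\ell_i,\quad b_ag_a\theta'_a
\end{array}$$
In degree $n+2$ we find the products of $g_a\theta_a$ with two exterior generators of total content zero, and the monomials
$$b_a^2\theta'_a,\qquad b_a\theta_a\ell_i,\qquad b_ag_a\theta'_a\ell_i,\qquad b_ag_a(\theta_a/h_{a,a+l})h_{a+1,a+l}\quad(2\le l<n).$$
All of these have filtration at least $f+n$. Hence the spectral sequence has no differentials leaving degrees $n$ and $n+1$, and $\partial(b_a\theta_a)=0$.

\emph{The differential.} The operator $b_{i+1}\iota(x_i)\delta_i^{\,n}$ changes the content by $c^{(i+1)}-c^{(i)}$. A monomial in our lists that contains $b_{i+1}$ has content $c^{(i+1)}$. So on content $c^{(a)}$ the operator acts only for $i=a$. The lists also show that the omitted terms of $\partial$ do not contribute. The monomial $b_a^2\theta'_a$ occurs in the differential of $b_ag_a\theta'_a$ and in no other. Therefore no cocycle involves $b_ag_a\theta'_a$.

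We have $\partial_{\mathrm{CE}}(g_a\theta_a)=0$ and
$$\partial_{\mathrm{CE}}\sum_i\gamma_i\ell_i=\pm\sum_{0\le i<j<n}(\gamma_i-\gamma_j)h_{i,j}h_{j,i+n}.$$
Thus $g_a\theta_a\sum\gamma_i\ell_i$ is killed by $\partial_{\mathrm{CE}}$ exactly when $\sum\gamma_i\ell_i$ lies in the span of $\ell_a$ and $\zeta=\sum_i\ell_i$. The derivation $\delta_a$ satisfies
$$\delta_ah_{a,a+l}=h_{a+1,a+l}\quad(2\le l\le n),\qquad\delta_ag_a=\ell_{a+1}-\ell_a,\qquad\delta_a\ell_{a+1}=-h_{a+1,a+n}.$$
It kills $h_{a,a+1}$, $\zeta$ and the factors of $\theta_{a+1}$. The Leibniz rule gives
$$\delta_a^{\,n}(g_a\theta'_a)=-n!\,\theta_{a+1},\qquad\delta_a^{\,n}(g_a\theta'_a\ell_a)=-n!\,\theta_{a+1}\ell_{a+1},$$
and $n!=-1$. For each of the three choices $m_a=1$, $m_a=\zeta$ and $m_a=\ell_a$ we obtain
$$\partial(g_a\theta_am_a)=\pm b_a\theta_am_a\pm b_{a+1}\theta_{a+1}m_{a+1}.$$
Since $n$ is even, each of these three cyclic systems has a one-dimensional kernel and cokernel. In degree $n$ the cohomology is the first kernel. In degree $n+1$ it is the sum of the first cokernel and the other two kernels.
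\end{proof}

\begin{corollary}\label{ext}
Let $1\le n\le p-1$ and $1\le k\le p-1$. If $(n,k)\ne(p-1,1)$, then $\Ext^{s,kq}=0$ for all $s\ge2$. For $n=p-1$ we have
$$\Ext^{2p-2,2p-2}\cong\ZZ/p,\qquad\Ext^{2p-1,2p-2}\cong\ZZ/p\oplus\ZZ/p .$$
\end{corollary}

\begin{proof}
We use the chromatic spectral sequence $H^{s,kq}(M^t)\Rightarrow\Ext^{s+t,kq}$, where $0\le t\le n$, see \cite[Section 5]{HS}. The column $t=0$ vanishes, and the column $t=1$ is concentrated in $s=0$ \cite[Section 5.2]{Rav}. For $t\ge2$ consider the sequence
$$0\to M_1^{t-1}\to M^t\xrightarrow{\ p\ }M^t\to0 .$$
The cohomology of $M^t$ is $p$-power torsion, so it vanishes whenever that of $M_1^{t-1}$ does. Theorem \ref{vanish} now gives the first claim.

For $n=p-1$, the central element $1+p\in\GG$ shows that $H^{*,q}(M^n)$ is killed by $p$. Hence
$$\dim H^s(\GG,\dt)=\dim H^{s,q}(M^n)+\dim H^{s-1,q}(M^n).$$
By Lemma \ref{stab}, the groups $H^{n,q}(M^n)$ and $H^{n+1,q}(M^n)$ have dimensions $1$ and $2$.
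\end{proof}

\section{The $E(n)$-local Picard groups}\label{sec:pic}

At height $p-1$ there is no horizontal vanishing line for the groups $\Ext^{s,t}$. In Subsection \ref{ss:tate} we describe them in high cohomological degrees. In Subsection \ref{ss:main} we show that those degrees neither create nor obstruct invertible spectra. Let $E$ be Morava $E$-theory of height $n$ over $\FF_{p^n}$.

\subsection{High cohomological degrees}\label{ss:tate}

\begin{remark}\label{tate}
Let $n=p-1$. Let $C_p\subset F\subset N_\GG\subset\GG$ be a subgroup of order $p$, the maximal finite subgroup of order $pn^3$, and the normalizer of $C_p$, as in \cite[Section 2]{BLL}. We use the following results.
\begin{enumerate}
\item (Hopkins--Miller, see \cite[Section 2]{HMS}.) The ring $\hat H^0(C_p,E_*)$ is a graded field, and
$$\hat H^*(F,E_*)=\FF_p[\alpha,\beta^{\pm1},\Delta^{\pm1}]/(\alpha^2),$$
with $|\alpha|=(1,q)$, $|\beta|=(2,pq)$ and $|\Delta|=(0,pnq)$. Up to units, the differentials of the Tate spectral sequence are generated by $d_{2n+1}\Delta=\alpha\beta^n$ and $d_{2n^2+1}(\alpha\Delta^n)=\beta^{n^2+1}$. Its $E_{2n^2+2}$-page is zero.
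\item (Symonds \cite{Sym}, see \cite[Section 3]{BLL}.) The group $N_\GG/C_p$ has cohomological dimension $n$ at $p$. In degrees $s>n^2$ the cohomology of $\GG$ with compact coefficients agrees with its Farrell--Tate cohomology and with the cohomology of $N_\GG$. There is an isomorphism of rings
$$\hat H^*(\GG,E_*)\cong\hat H^*(F,E_*)\otimes\Lambda(a_0,\dots,a_{n-1}),\qquad|a_i|=(1,p^2qi),$$
and restriction to $F$ is the identity on the first factor.
\item (\cite{BLL}.) The class $\beta$ is a permanent cycle for $\GG$. After it is inverted, the homotopy fixed point spectral sequence of $\GG$ has the $E_2$-term in (ii). It is a direct sum of shifted copies of the spectral sequence in (i), one for each monomial $a_I$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{high}
For $n=p-1$ the map $\Ext^{s,*}\to H^s(\GG,E_*)$ is bijective if $s>n^2+n$.
\end{lemma}

\begin{proof}
For $0\le t\le n$ let $Q_t$ be the cone of the corresponding map of complexes modulo $I_t=(v_0,\dots,v_{t-1})$, where $v_0=p$. Morava's change of rings theorem gives $Q_n=0$.

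We show that $v_t$ is locally nilpotent on $H^s(Q_t)$ for $t<n$ and $s>n^2$. On the source this holds because $v_t^{-1}E(n)_*/I_t$ has no cohomology above degree $t^2$, as $t<p-1$. For the target, the product of the $C_p$-conjugates of $v_t$ is invariant, is congruent to $v_t^p$ modulo $I_t$, and lies in the maximal ideal. Transfers from the trivial group also lie in the maximal ideal, so by Remark \ref{tate}(i) this product is a transfer. Hence $v_t^p$ kills $H^{>0}(C_p,E_*/I_t)$. By Remark \ref{tate}(ii) and the Hochschild--Serre spectral sequence, $v_t$ is nilpotent on $H^s(\GG,E_*/I_t)$.

The cone of $v_t$ on $Q_t$ is $Q_{t+1}$. Descending induction now gives $H^s(Q_t)=0$ for $s\ge n^2+n-t$.
\end{proof}

\subsection{The main theorem}\label{ss:main}

\begin{theorem}\label{main}
Let $p\ge5$ and $1\le n\le p-1$. Then
$$\Pic^0(E(n))\cong\Ext^{2p-1,2p-2}_{E(n)_*E(n)}(E(n)_*,E(n)_*)\cong
\begin{cases}0,&n<p-1,\\ \ZZ/p\oplus\ZZ/p,&n=p-1.\end{cases}$$
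In particular, the comodule $E(p-1)_*$ has exactly $p^2$ realizations in the $E(p-1)$-local category.
\end{theorem}

\begin{proof}
The $E(n)$-local category is the totalization of the module categories of the rings $E^{\wedge\bullet+1}$. This is a consequence of the Hopkins--Ravenel theorem, see \cite{Mat}. Let $\mathfrak{pic}$ denote the Picard spectrum, and put $\mathcal P=\Tot\tau_{\ge2}\mathfrak{pic}(E^{\wedge\bullet+1})$. Then $\pi_0\mathcal P$ classifies invertible spectra $X$ together with an isomorphism of comodules $E_*X\cong E_*$. The automorphism group $\ZZ_{(p)}^\times$ of this comodule is realized by self maps, so $\pi_0\mathcal P=\Pic^0(E(n))$.

By sparseness, the descent spectral sequence for $\mathcal P$ has the terms $\Ext^{s,kq}$ with $k\ge1$. We say that such a term lies in row $k$. It lies in the stem $kq+1-s$. By Corollary \ref{ext}, the rows $2\le k\le p-1$ vanish in stems $\le2$.

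Let $n<p-1$. Then row $1$ vanishes in these stems too. So do the rows $k\ge p$, since $\Ext^{s,*}=0$ for $s>n^2+n$ by \cite[Theorem 5.1]{HS}. Thus $\pi_0\mathcal P=0$.

Now let $n=p-1$. By Lemma \ref{high}, the rows $k\ge p$ agree with $\hat H^*(\GG,E_*)$ in stems $\le2$. In particular all terms in the stems $0$ and $1$ are finite, and the spectral sequence converges to $\pi_0\mathcal P$. A differential $d_r$ leaving row $k$ agrees with the corresponding differential in the Adams spectral sequence of the local sphere if $r\le kq$ \cite[Comparison Tool 5.2.4]{MS}. For $k\ge p$ this covers all differentials in Remark \ref{tate}.

The monomial $\alpha^\varepsilon\beta^j\Delta^ia_I$ lies in the row $\varepsilon+pj+pni+p^2\sum I$. So only rows $k\equiv0,1$ modulo $p$ occur. The differential $d_{2n+1}$ goes from rows $\equiv0$ to the next row, and $d_{2n^2+1}$ goes from rows $\equiv1$ up by $n$ rows. Every differential in Remark \ref{tate}(iii) that ends in a row $k>p$ therefore starts in a row $\ge p$. It follows that, in the stems $0$ and $-1$, the rows $k>p$ vanish on the page $E_{2n^2+2}$.

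In row $p$ we have $\varepsilon=0$ and $j+ni\equiv1$ modulo $p$. The kernel of $d_{2n+1}$ has a basis indexed by the monomials with $p\mid i$. For these $j\equiv1$ modulo $p$, so
$$s=2j+\#I\equiv2+\#I\pmod{2p},\qquad0\le\#I\le p-1 .$$
In the stem $0$ we have $s=pq+1$, and there is no solution. In the stem $-1$ we have $s=pq+2$, and the kernel is one-dimensional. It is spanned by the cycle $\beta^{pn+1}\Delta^{-p}$. Nothing can hit row $1$, so we have shown that
$$\Pic^0(E(n))=\ker\bigl(d_{2n^2+1}\colon\Ext^{q+1,q}\to\FF_p\{\beta^{pn+1}\Delta^{-p}\}\bigr).$$

To see that this differential is zero, we map to the spectral sequence for $(\tau_{\ge2}\mathfrak{pic}\,E)^{hF}$. There the class $\beta^{pn+1}\Delta^{-p}$ is still nonzero on the page $E_{2n^2+1}$, because the rows $2\le k\le p-1$ vanish for $s>0$. The group in row $1$ and stem $0$ is spanned by $\alpha\beta^n\Delta^{-1}$, and this class is a permanent cycle, as in \cite{HMS}. Indeed, the suspension $\Sigma^{pnq}E$, with its homotopy trivialized by means of $\Delta$, defines an element of $\pi_0$. Its leading term is the first obstruction to extending the trivialization, which is $\pm\Delta^{-1}d_{2n+1}\Delta$. By naturality the differential vanishes. Thus $\Pic^0(E(n))\cong\Ext^{q+1,q}$, and Corollary \ref{ext} finishes the proof.
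\end{proof}

\appendix
\section{Traces of endofunctors}\label{app}

The material of this appendix is standard, see for instance \cite{Zhu}. We include the short proofs.

\begin{definition}
Let $\cC$ be a small dg category over $\FF_p$ with an endofunctor $\Psi$. The {\bf trace} of $\Psi$ is the derived coend
$$\Tr(\cC,\Psi)=\int^{M\in\cC}\RHom(M,\Psi M).$$
If $M$ generates $\cC$ as a thick subcategory, this is the Hochschild homology of $\RHom(M,M)$ with coefficients in $\RHom(M,\Psi M)$.
\end{definition}

\begin{lemma}\label{traces}
\begin{enumerate}
\item For functors $a\colon\cC\to\cC'$ and $b\colon\cC'\to\cC$ we have $\Tr(\cC,ba)\simeq\Tr(\cC',ab)$.
\item Let $\cC'\subset\cC$ be a full subcategory preserved by $\Psi$, such that each object is carried into $\cC'$ by some power of $\Psi$. Then $\Tr(\cC',\Psi)\simeq\Tr(\cC,\Psi)$. In particular, a locally nilpotent functor has trace zero.
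\item Let $\Gamma$ be an affine group scheme over $\FF_p$ whose simple representations are absolutely simple. Let $\mathcal B$ be a bounded below complex of representations of $\Gamma\times\Gamma$. Suppose that $\Psi(M)=\RG(1\times\Gamma,\mathcal B\otimes M)$ preserves $\cC(\Gamma)$. Then $\Tr(\cC(\Gamma),\Psi)\simeq\RG(\Gamma,\mathcal B)$, where $\Gamma$ acts diagonally.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the Yoneda lemma both sides are the coend over $M$ and $M'$ of $\RHom(M,bM')\otimes\RHom(M',aM)$.

(ii) Let $\cC^{(r)}$ consist of the objects that $\Psi^r$ carries into $\cC'$. Apply (i) to $\Psi\colon\cC^{(r+1)}\to\cC^{(r)}$ and the inclusion. This shows that the inclusion induces an equivalence on traces. The trace commutes with the union over $r$.

(iii) Restriction to the diagonal and evaluation define a natural map
$$\int^M\RG(\Gamma\times\Gamma,\mathcal B\otimes(M^*\boxtimes M))\longrightarrow\RG(\Gamma,\mathcal B)$$
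for every bounded below $\mathcal B$. Under our hypothesis its source is the trace. Both sides are exact in $\mathcal B$ and commute with filtered colimits that are uniformly bounded below. So we may assume that $\mathcal B$ is a finite complex, and then that $\mathcal B=X\boxtimes Y$ is simple. In this case the source is the coend of $\RHom(M,X)\otimes\RHom(Y^*,M)$, which is $\RHom(Y^*,X)=\RG(\Gamma,X\otimes Y)$.
\end{proof}

\end{document}
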